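\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Esp}{\mathbf{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dive}{div}

\title{Wasserstein Distance Estimation\\ at the Cost of Numerical Integration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Known methods need time $\epsilon^{-\Omega(d)}$ to compute the squared Wasserstein distance between two general densities in dimension $d$ to accuracy $\epsilon$, unless their smoothness grows with $d$. We show that the exponent need not grow with $d$ when the densities can be evaluated pointwise. For positive densities on the torus with any H\"older smoothness $s>0$, we give a randomized algorithm that returns the distance, or the value of the optimal transport map at a given point, in time $O(\epsilon^{-2d/(d+2s)-\delta})$ for every $\delta>0$. The exponent $2d/(d+2s)$ is below $2$ in every dimension and coincides with that of numerical integration. We prove that it is optimal for the distance, and that the optimal exponent for deterministic algorithms is $d/s$. The algorithm applies multilevel Monte Carlo to an integral representation of the transport map that is almost insensitive to errors in the map itself.
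\end{abstract}

\section{Introduction}

Optimal transport serves to compare probability densities in imaging, in statistics and in machine learning~\cite{PC19}. These densities are often given by a formula, or by a program that evaluates them. The usual way to compute $W_2^2(\mu,\nu)$ is then to replace $\mu$ and $\nu$ by discrete measures, on a grid or on random samples, and to solve the discrete problem. At fixed smoothness, this takes a number of atoms that is a power of $1/\epsilon$ with exponent proportional to $d$. Numerical integration meets the same difficulty and has a classical remedy, since Monte Carlo reaches accuracy $\epsilon$ with $\epsilon^{-2}$ evaluations in any dimension. It is not clear that transport admits such a remedy, because the optimal map at one point depends nonlinearly on both densities everywhere. We show that it does.

\paragraph{Optimal transport from density evaluations.}
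We work on $\TT^d=(\RR/\ZZ)^d$ with the squared distance as cost. For $s,M>0$, let $\Dd(s,M)$ be the set of probability densities with $\Vert\log\mu\Vert_{C^s}\le M$. Here $C^s$ is the H\"older class with $\lceil s\rceil-1$ derivatives, so that $s=1$ means Lipschitz. An algorithm may depend on $d,s,M$ and sees $\mu,\nu\in\Dd(s,M)$ only through point evaluations. Its running time counts these evaluations, arithmetic operations, elementary functions and uniform random draws. We write the optimal map from $\mu$ to $\nu$ as $T(x)=x+v(x)$, so that $W_2^2(\mu,\nu)=\int|v|^2\dd\mu$.

\paragraph{The proposed estimator.}
The field $v$ is a gradient, and $T$ conserves mass. We combine these two facts to write $v(x)$ as the expectation of a function of the values of $v$ at two random points. The derivative of this function in those values nearly vanishes at the true solution. Crude estimates of $v$ at random points therefore give a much better estimate at $x$, and a bounded number of nested rounds reaches accuracy $\epsilon$. The recursion starts from the solution of the transport problem between two interpolants of $\mu$ and $\nu$, which also serves as a control variate.

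\paragraph{Contributions.}
\begin{itemize}[label={--}]
\item In Section~\ref{sec:rep}, we derive the representation of the transport map. It requires no derivative of the densities.
\item In Section~\ref{sec:det}, we solve the interpolated problem to high accuracy in almost linear time. This gives a deterministic algorithm with exponent $d/s$.
\item In Section~\ref{sec:rand}, we prove the main result: $W_2^2(\mu,\nu)$ and $T(x)$ can be computed to accuracy $\epsilon$ in randomized time $O(\epsilon^{-2d/(d+2s)-\delta})$. In particular, time $O(\epsilon^{-2})$ suffices for every $d$ and every $s>0$.
\item In Section~\ref{sec:lower}, we show that neither exponent can be improved for $W_2^2$, even if only evaluations are counted.
\end{itemize}

\paragraph{Previous Works.}
Our starting point is the work of Chizat, Roussillon, L\'eger, Vialard and Peyr\'e~\cite{CRLVP20}. For Lipschitz log-densities on the torus, under a Fisher information condition and given exact cell masses, they estimate $W_2^2$ with the Sinkhorn divergence in time $O(\epsilon^{-(3d+3)/2})$. See also Berman~\cite{Ber20}. Their exponent is $6$ for $d=3$ and $16.5$ for $d=10$. For Lipschitz log-densities, ours is $6/5$ and $5/3$.

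From independent samples, Manole et al.~\cite{MBNW24} obtain the rate $n^{-2(s+1)/(2s+d)}+n^{-1/2}$ for $d\geq 3$, and Jacobs and Phillips~\cite{JP26} study the running time of an estimator that moves the samples to a grid. The closest result in spirit is that of Vacher et al.~\cite{VMRBV21}, whose running time approaches $\tilde O(\epsilon^{-4})$ when the smoothness is large compared with $d$. To our knowledge, no bound with an exponent bounded in $d$ was known at fixed smoothness. As in~\cite{VMRBV21}, our constants depend on $d$. When $d$ is part of the input, high-accuracy transport is \#P-hard in general~\cite{TSK23}.

The exponents $d/s$ and $2d/(d+2s)$ are those of Bakhvalov for integration~\cite{Bak59,Nov88}, and we use his ideas of subtracting an interpolant and of hiding random bumps. Heinrich~\cite{Hei06} determined the randomized complexity of linear elliptic equations. Our recursion is a multilevel Monte Carlo method~\cite{Hei98,Gil08}, nested as in the multilevel Picard schemes for semilinear equations~\cite{EHJK21}. The Monge--Amp\`ere equation is fully nonlinear, and here it involves composition with a density that need not be Lipschitz. The representation of Section~\ref{sec:rep} removes both obstacles. It borrows the freezing of coefficients from Schauder theory, and the cancellation of first-order errors from debiased estimation~\cite{Che18}.

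\paragraph{Notations.}
Functions on $\TT^d$ are identified with periodic functions on $\RR^d$. We set $\alpha=\min\{s,1/2\}$. Given $\epsilon$ and $\delta$, we set
\[
L=\log_2(1/\epsilon),\qquad K=\epsilon^{-\delta},\qquad r=K^{-3/\alpha}.
\]
The constants $C,c>0$ depend only on $d,s,M$, while the notation $O(\cdot)$ may also hide a dependence on $\delta$. A factor $K^C$ in a running time is thus harmless, as it is absorbed by renaming $\delta$. We take $\delta$ small in terms of $d,s,M$, and then $\epsilon$ small, so that any fixed power of $L$ is at most $K$. A quantity is \emph{negligible} if it is $O(\epsilon^p)$ for every $p$.

\section{An integral representation of the transport map}\label{sec:rep}

Call a pair of densities \emph{regular} if both belong to $\Dd(\alpha,M')$. Here $M'$ depends only on $d,s,M$ and is large enough for this class to contain $\Dd(s,M)$ and the interpolants of Section~\ref{sec:det}. We use the regularity theory of transport on the torus in the following form~\cite{Caf90,CE99,MBNW24}. For a regular pair, $v=\nabla u$ with $u$ periodic, $T$ is a diffeomorphism of $\RR^d$, and $H=\nabla T=\Id+\nabla^2u$ satisfies
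\begin{equation}\label{eq:reg}
\Vert u\Vert_{C^{2,\alpha}}\le C,\qquad C^{-1}\Id\preceq H\preceq C\,\Id,\qquad \nu(T)\det H=\mu .
\end{equation}
The next lemma collects two standard consequences, proved in Appendix~\ref{app:prelim}.

\begin{lemma}\label{lem:prelim}
Let $(\mu,\nu)$ and $(\mu',\nu')$ be regular pairs with displacements $v$ and $v'$.
\begin{enumerate}[label=(\roman*)]
\item $\Vert v-v'\Vert_\infty\le C(\Vert\mu-\mu'\Vert_\infty+\Vert\nu-\nu'\Vert_\infty)$.
\item For $0<\eta\le1/2$, a trigonometric polynomial $\tilde v$ with $\Vert\tilde v-v\Vert_{C^1}\le\eta$ can be computed deterministically in time $\eta^{-C}$.
\end{enumerate}
\end{lemma}

Fix a regular pair $(\mu,\nu)$ and a point $x$. By Lemma~\ref{lem:prelim}(ii), we compute in time $K^C$ a symmetric matrix $A=A(x)$ with $|A-H(x)|\le K^{-3}$. After rounding its entries, $A(x)$ takes at most $K^C$ values as $x$ varies. Let $g$ be the density of $\mathcal N(0,2A^{-1})$ and let
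\[
P_\tau v(x)=\int_{\RR^d} g(\zeta)\,v(x+\tau\zeta)\dd\zeta .
\]
Since $g$ is even, $|P_\tau v(x)-v(x)|\le C\tau^{1+\alpha}$. We treat separately the scales $\tau\le r$ and the remainder $P_rv(x)$.

\paragraph{Fine scales.}
For a vector field $w$, scalar functions $p,q$, a center $a\in\RR^d$ and $z=x+\tau\zeta$, define
\begin{multline*}
\Phi^a_{\tau,\zeta}(w,p,q)=\nabla^2g(\zeta)A^{-1}(w(z)-a)\\
-\frac{\tau}{\mu(x)}\Big[p(z)\,\nabla g\Big(A^{-1}\frac{z+w(z)-x-a}{\tau}\Big)-\det(A)\,q(x+a+\tau A\zeta)\,\nabla g(\zeta)\Big].
\end{multline*}
This expression reads each of $w,p,q$ at a single point. Below, $p$ and $q$ are always bounded by $C$.

\begin{proposition}\label{prop:fine}
Let $0<\tau\le r$.
\begin{enumerate}[label=(\roman*)]
\item For every $a$ and every regular pair $(\mu',\nu')$ with displacement $v'$,
\[
\tau\partial_\tau P_\tau v'(x)=2\int_{\RR^d}\Phi^a_{\tau,\zeta}(v',\mu',\nu')\dd\zeta .
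\]
If $|a-v'(x)|\le2\tau$, the integrand is bounded by $Ce^{-c|\zeta|^2}$.
\item $\Phi^a_{\tau,\zeta}$ is $C$-Lipschitz in the values of $w,p,q$, and $|\Phi^a_{\tau,\zeta}|\le C(|w(z)-a|+\tau)$.
\item If $|\zeta|_\infty\le L$, and $|a-v(x)|$ and $|w(z)-v(z)|$ are at most $e\le K^{-3}\tau$, then
\[
\big|\Phi^a_{\tau,\zeta}(w,\mu,\nu)-\Phi^a_{\tau,\zeta}(v,\mu,\nu)\big|\le CL^2K^{-3}e .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(i) We use $\zeta g=-2A^{-1}\nabla g$, then the symmetry of $\nabla v'$, then an integration by parts:
\[
\tau\partial_\tau P_\tau v'(x)=-2\tau\int\nabla v'(x+\tau\zeta)A^{-1}\nabla g(\zeta)\dd\zeta=2\int\nabla^2g(\zeta)A^{-1}v'(x+\tau\zeta)\dd\zeta .
\]
Subtracting $a$ from $v'$ does not change the last integral. The bracket in $\Phi$ integrates to zero. Indeed, its two terms integrate the function $y\mapsto\tau^{-d}\nabla g(A^{-1}(y-x-a)/\tau)$ against $T'_\#\mu'$ and against $\nu'$, where $T'(z)=z+v'(z)$. The Gaussian bound follows from $|T'(z)-x-a|\ge\tau(c|\zeta|-2)$.

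(ii) The size bound is immediate. The derivatives in the values of $p$ and $q$ are at most $C\tau$. The derivative in $w(z)$ is
\begin{equation}\label{eq:der}
\Big[\nabla^2g(\zeta)-\frac{p(z)}{\mu(x)}\nabla^2g(\zeta')\Big]A^{-1},\qquad \zeta'=A^{-1}\frac{z+w(z)-x-a}{\tau},
\end{equation}
which is bounded.

(iii) On the segment from $v(z)$ to $w(z)$, Eq.~\eqref{eq:reg} gives
\[
|z+w(z)-x-a-\tau H(x)\zeta|\le C(L\tau)^{1+\alpha}+2e .
\]
Since $r^\alpha=K^{-3}$, we get $|\zeta'-\zeta|\le CL^2K^{-3}$ and $|\mu(z)/\mu(x)-1|\le CLK^{-3}$. So~\eqref{eq:der} is at most $CL^2K^{-3}$ on this segment.
\end{proof}

\paragraph{Coarse scales.}
At scales larger than $r$ the coefficients cannot be frozen, but few frequencies are involved. Let $N=\lceil L/r\rceil$ and
\[
\psi(y)=\sum_{j\in\ZZ^d,\ |j|_\infty\le N}e^{-4\pi^2r^2\langle j,A^{-1}j\rangle}\cos(2\pi\langle j,x-y\rangle).
\]
This is the truncated Fourier series of the kernel of $P_r$. For any bounded $v'$, the difference $\int_{\TT^d}\psi v'-P_rv'(x)$ is at most $K^Ce^{-cL^2}\Vert v'\Vert_\infty$, which is negligible.

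\begin{lemma}\label{lem:adj}
In time $K^C$, one can compute trigonometric polynomials $\chi:\TT^d\to\RR^d$ and $\sigma:\TT^d\to\RR^{d\times d}$, with degrees and $C^2$ norms at most $K^C$, such that the rows of $\sigma$ are divergence free and
\[
\Vert\psi\,\Id-\sigma-\mu\,(\nabla\chi)\circ T\Vert_\infty\le CK^{-3}.
\]
The triple $(\psi\,\Id,\chi,\sigma)$ is a linear combination of $K^C$ triples that do not depend on $x$.
\end{lemma}

The proof, in Appendix~\ref{app:prelim}, solves the linearized Monge--Amp\`ere equation to low accuracy. Define
\[
\Psi_y(w,p,q)=(\psi(y)\Id-\sigma(y))w(y)-p(y)\chi(y+w(y))+q(y)\chi(y).
\]

\begin{proposition}\label{prop:coarse}
There is a threshold $e_*=K^{-C}$, with $e_*^\alpha\le K^{-9}$, such that the following holds.
\begin{enumerate}[label=(\roman*)]
\item For every regular pair, $\int_{\TT^d}\Psi_y(v',\mu',\nu')\dd y-P_rv'(x)$ is negligible.
\item $\Psi_y$ is $K^C$-Lipschitz in the values of $w,p,q$.
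\item If $|w(y)-v(y)|\le e\le e_*$, then $|\Psi_y(w,\mu,\nu)-\Psi_y(v,\mu,\nu)|\le CK^{-3}e$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\int\sigma v'=0$ because $v'$ is a periodic gradient, and the terms in $\chi$ cancel because $T'_\#\mu'=\nu'$. This gives (i), and (ii) is clear. The derivative in $w(y)$ is $\psi\,\Id-\sigma-\mu\nabla\chi(y+w(y))$. By Lemma~\ref{lem:adj} it is at most $CK^{-3}+K^Ce$, which gives (iii).
\end{proof}

Integrating Proposition~\ref{prop:fine}(i) in $\tau$ and truncating the Gaussian tails yields the representation. For $\epsilon^3\le h\le r$, any regular pair $(\mu',\nu')$, and any centers with $|a(\tau)-v'(x)|\le2\tau$,
\begin{multline}\label{eq:rep}
v'(x)=\int_{\TT^d}\Psi_y(v',\mu',\nu')\dd y\\
-2\int_h^r\!\!\int_{[-L,L]^d}\Phi^{a(\tau)}_{\tau,\zeta}(v',\mu',\nu')\dd\zeta\,\frac{\mathrm d\tau}{\tau}+O(h^{1+\alpha}).
\end{multline}
If $v$ is known within $e\le e_*$, we will take $h=K^3e$. The bound $e_*^\alpha\le K^{-9}$ then ensures
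\begin{equation}\label{eq:cut}
h\le r/K,\qquad h^{1+\alpha}\le K^{-3}e .
\end{equation}
Evaluating~\eqref{eq:rep} on an approximation of $v$ thus reduces the error by a factor $L^CK^{-3}$. It remains to compute the integrals cheaply.

\section{Performance analysis of the estimators}

\subsection{Analysis of the deterministic estimator}\label{sec:det}

Let $1/\ell$ be an integer, with $\ell$ of order $\epsilon^{1/s}$ or $\epsilon^{2/(d+2s)}$. Evaluate $\mu$ on the grid of mesh $\ell$. Around each node, form a tensor Lagrange interpolant of degree $\lceil s\rceil$, and glue these polynomials with a smooth partition of unity, using the same rule at every node. The rule reproduces constants, so the integral of the result is the average of the grid values. Dividing by this average gives a density $\mu^0$, which can be evaluated in constant time. Define $\nu^0$ likewise. Taylor's formula gives
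\begin{equation}\label{eq:interp}
\Vert\mu^0-\mu\Vert_\infty\le C\ell^s,\qquad \Vert\nabla\mu^0\Vert_\infty\le C\ell^{\alpha-1},\qquad \Vert\partial^\gamma\mu^0\Vert_\infty\le C_\gamma\ell^{-|\gamma|}
\end{equation}
for all multi-indices $\gamma$, and the same for $\nu^0$. By the first two bounds, $(\mu^0,\nu^0)$ is regular. Let $v^0$ be its displacement.

\begin{proposition}\label{prop:solver}
In deterministic time $O(\ell^{-d}K^C)$, one can compute $W_2^2(\mu^0,\nu^0)$ within $\epsilon^2$, and a field $\bar v$ with $\Vert\bar v-v^0\Vert_\infty\le\epsilon^2$ that can be evaluated in time $O(1)$.
\end{proposition}

\begin{proof}[Proof idea]
We iterate the representation on a grid slightly finer than $\ell$. The quadratures only need to be accurate at the exact solution, which is smooth. Richardson extrapolation reduces the term $O(h^{1+\alpha})$, and a fast Gauss transform computes all the sums at once. The full proof is in Appendix~\ref{app:solver}.
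\end{proof}

\begin{theorem}\label{thm:det}
For all $d\ge1$ and $s,M,\delta>0$, a deterministic algorithm computes, for any $\mu,\nu\in\Dd(s,M)$, the value $W_2^2(\mu,\nu)$ within $\epsilon$ and the map $T$ within $\epsilon$ in uniform norm, in time $O(\epsilon^{-d/s-\delta})$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:prelim}(i) and~\eqref{eq:interp}, replacing $(\mu,\nu)$ by $(\mu^0,\nu^0)$ changes $v$ and $\int|v|^2\dd\mu$ by at most $C\ell^s$. Apply Proposition~\ref{prop:solver} with $\ell^s$ a small multiple of $\epsilon$.
\end{proof}

\subsection{Performance of the multilevel estimator}\label{sec:rand}

We now take the much coarser mesh $1/\ell=\lceil\epsilon^{-2/(d+2s)}\rceil$ and correct $\bar v$ by sampling. Choose $e_0=C\ell^s$ so that $\mu-\mu^0$, $\nu-\nu^0$, $v-v^0$ and $v-\bar v$ are uniformly bounded by $e_0$. Since $\delta$ is small, $e_0\le e_*$. Set $e_n=2^{-n}e_0$, and let $n_*\le L$ be the first index with $e_{n_*}\le\epsilon/K$. Then
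\begin{equation}\label{eq:balance}
\ell^{-d}+4^{n_*}\le K^C\epsilon^{-2d/(d+2s)} .
\end{equation}

\paragraph{The recursion.}
We define random routines $\hat v_n$, meant to have error at most $e_n$. Every call uses fresh randomness. Set $\hat v_0=\bar v$. For $1\le n\le n_*$, the call $\hat v_n(x)$ proceeds as follows, with $\Phi$ and $\Psi$ built for the pair $(\mu,\nu)$ at the point $x$.
\begin{enumerate}
\item Set $m=\max\{0,n-\lceil\log_2K\rceil\}$ and $h=K^3e_m$. Make one call $a=\hat v_m(x)$.
\item Let $y$, $\log\tau$ and $\zeta$ be independent and uniform on $\TT^d$, $[\log h,\log r]$ and $[-L,L]^d$. With $\Lambda=2(2L)^d\log(r/h)$, define
\begin{align*}
F_k&=\Psi_y(\hat v_k,\mu,\nu)-\Lambda\,\Phi^{a}_{\tau,\zeta}(\hat v_k,\mu,\nu)\qquad(0\le k\le m),\\
F_{-1}&=\Psi_y(\bar v,\mu^0,\nu^0)-\Lambda\,\Phi^{a'}_{\tau,\zeta}(\bar v,\mu^0,\nu^0),
\end{align*}
where $a'=a$ if $\tau\ge e_0$ and $a'=\bar v(x)$ otherwise. Evaluating $F_k$ takes two calls to $\hat v_k$.
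\item For $0\le k\le m$, average $N_k$ independent copies of $F_k-F_{k-1}$, whose two terms share $(y,\tau,\zeta)$. Return $\bar v(x)$ plus the sum of these averages. We take $N_0=\lceil K^{C}4^n\rceil$ and $N_k=\lceil L^{C}4^{n-k}\rceil$ for $k\ge1$, with $C$ large enough.
\end{enumerate}

\begin{theorem}\label{thm:main}
For all $d\ge1$ and $s,M,\delta>0$, there is a randomized algorithm with running time
\[
O\big(\epsilon^{-\frac{2d}{d+2s}-\delta}\big)
\]
that, for any $\mu,\nu\in\Dd(s,M)$ and any given $x\in\TT^d$, returns $W_2^2(\mu,\nu)$ and $T(x)$ within $\epsilon$ with probability at least $1-\epsilon$.
\end{theorem}

\begin{proof}
We analyze an idealized process in which every output of $\hat v_k$ at a point $z$ with error larger than $e_k$ is replaced by $v(z)$. In this process all subcalls are accurate. We will show that each call triggers a replacement with negligible probability, and that there are at most $\epsilon^{-C}$ calls. The true and idealized processes then coincide outside an event of negligible probability. Consider a call $\hat v_n(x)$ and condition on $a$.

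\textbf{Bias.} The conditional mean of the output is $\bar v(x)+\Esp F_m-\Esp F_{-1}$. We have $|a-v(x)|\le e_m\le K^{-3}\tau$. Hence~\eqref{eq:rep}, \eqref{eq:cut} and part (iii) of Propositions~\ref{prop:fine} and~\ref{prop:coarse} give
\[
|\Esp F_m-v(x)|=O(L^CK^{-3}e_m).
\]
The choice of $a'$ ensures $|a'-v^0(x)|\le2\tau$ for every $\tau\in[h,r]$, so~\eqref{eq:rep} also applies to $(\mu^0,\nu^0)$. With part (ii) of both propositions to pass from $v^0$ to $\bar v$, it gives
\[
|\Esp F_{-1}-\bar v(x)|=O(K^{-3}e_m+K^C\epsilon^2).
\]
Since $e_m\le2Ke_n$ and $e_n\ge\epsilon/(2K)$, the bias is at most $e_n/2$.

\textbf{Fluctuations.} For $k\ge1$, Propositions~\ref{prop:fine}(ii) and~\ref{prop:coarse}(iii) give
\[
|F_k-F_{k-1}|\le L^Ce_k .
\]
For $k=0$, the two terms $\Psi_y$ differ only through the densities, hence by at most $K^Ce_0$. When $\tau\ge e_0$, the two terms $\Phi$ also differ only through the densities, read at the same points. When $\tau<e_0$, each of them is at most $CLe_0$ by the size bound in Proposition~\ref{prop:fine}(ii). Thus $|F_0-F_{-1}|\le K^Ce_0$.

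Now $e_k^2/e_n^2=4^{n-k}$. By Hoeffding's inequality and the choice of $N_k$, each average is within $e_n/(2L+2)$ of its mean, except with probability at most $Ce^{-L^2}$. There are at most $L+1$ averages, so a replacement has negligible probability.

\textbf{Cost.} Let $t_n$ bound the time of a call at level $n$. The term $k=0$ involves no recursion, so
\[
t_n\le K^C4^n+t_m+\sum_{k=1}^mL^C4^{n-k}(K^C+t_k+t_{k-1}).
\]
Therefore $\bar t_n=\max_{k\le n}4^{-k}t_k$ satisfies $\bar t_n\le K^C+L^C\bar t_m$. Each passage from $n$ to $m$ either reaches $0$ or lowers the level by at least $\delta L$. So there are at most $1+1/\delta$ passages, and $t_n\le L^{C/\delta}K^C4^n\le K^{C+1}4^n$. With~\eqref{eq:balance} and Proposition~\ref{prop:solver}, this proves the claim for $T(x)$.

\textbf{The distance.} For $y$ uniform on $\TT^d$, set $D_k=|\hat v_k(y)|^2\mu(y)$ and $D_{-1}=|\bar v(y)|^2\mu^0(y)$. Then $|D_k-D_{k-1}|\le Ce_k$, and
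\[
W_2^2(\mu,\nu)=W_2^2(\mu^0,\nu^0)+\sum_{k=0}^{n_*}\Esp[D_k-D_{k-1}]+O(\epsilon/K).
\]
Estimate the $k$-th expectation with $\lceil L^54^{n_*-k}\rceil$ copies. By Hoeffding's inequality the total error is $O(\epsilon/K)$, outside an event of negligible probability. The time is at most $K^C4^{n_*}$, and we conclude by~\eqref{eq:balance}.
\end{proof}

\paragraph{Euclidean cost on a cube.}
For $s\le1$, both theorems also hold for densities on $[0,1/2]^d$ with the Euclidean cost. Extend the densities evenly in each coordinate and normalize, which preserves the smoothness. By uniqueness $u$ is even in each coordinate, so $v_i=0$ where $x_i\in\frac12\ZZ$. As $T_i$ increases with $x_i$, the map $T$ preserves each of the $2^d$ cubes. Its restriction is the gradient of a convex function, hence is the Euclidean optimal map, and the two costs agree.

\section{Optimality of the exponents}\label{sec:lower}

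\begin{theorem}\label{thm:lower}
Let $d\ge1$, $s,M>0$, and let $\epsilon$ be small. Consider an algorithm that returns $W_2^2(\mu,\nu)$ within $\epsilon$, with probability at least $2/3$, for all $\mu,\nu\in\Dd(s,M)$. In the worst case it makes at least $c\,\epsilon^{-2d/(d+2s)}$ evaluations, and at least $c\,\epsilon^{-d/s}$ if it is deterministic.
\end{theorem}

\begin{proof}
Take $\nu=1$ and write $W(\mu)=W_2^2(\mu,\nu)$. Let $f_\mu=-2u$ be the Kantorovich potential of $\mu$. By duality,
\begin{equation}\label{eq:convex}
\int f_\mu\,(\mu'-\mu)\le W(\mu')-W(\mu)\le\int f_{\mu'}\,(\mu'-\mu).
\end{equation}
Fix a smooth density $\mu_*\ne1$ in $\Dd(s,M/2)$. Its potential is not constant, so there are disjoint cubes $R$ and $R+y$ with $f_{\mu_*}(z)-f_{\mu_*}(z+y)\ge2c$ on $R$. For small $\ell$, place in $R$ a number $Q\asymp\ell^{-d}$ of disjoint smooth nonnegative bumps $\beta_j$, of width $\ell$ and of height a small multiple of $\ell^s$. For $\xi\in\{-1,1\}^Q$, the density
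\[
\mu_\xi=\mu_*+\sum_j\xi_j\big(\beta_j-\beta_j(\cdot-y)\big)
\]
belongs to $\Dd(s,M)$. By Lemma~\ref{lem:prelim}(i), $f_{\mu_\xi}(z)-f_{\mu_\xi}(z+y)\ge c$ on $R$ for all $\xi$. So by~\eqref{eq:convex}, switching one sign from $-1$ to $1$ increases $W(\mu_\xi)$ by an amount between $c\ell^{s+d}$ and $C\ell^{s+d}$. An evaluation reveals at most one sign.

If a deterministic algorithm reads at most $Q/2$ signs, setting all the others to $1$ or to $-1$ gives two values of $W$ that are $c\ell^s$ apart. This proves the second bound.

For the first bound, draw independent signs with mean $\rho$, or with mean $-\rho$, where $\rho=C'/\sqrt Q$. By a monotone coupling, the two expectations of $W$ differ by at least $c\rho Q\ell^{s+d}$. By the Efron--Stein inequality, both standard deviations are at most $C\sqrt Q\,\ell^{s+d}$. For $C'$ large, an algorithm with accuracy $c\ell^{s+d/2}$ therefore identifies the prior with probability at least $0.6$. Each revealed sign contributes at most $C\rho^2$ to the relative entropy between the two laws of the answers. By Pinsker's inequality, $cQ$ evaluations are needed. It remains to take $\ell^{s+d/2}\asymp\epsilon$.
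\end{proof}

\section{Conclusion and open questions}

For positive H\"older densities that can be evaluated, computing the squared Wasserstein distance has the same complexity exponents as computing an integral, with or without randomization. The result concerns exponents only. The hidden constants grow quickly with $d$ and $1/\delta$, and we do not claim that the algorithm is practical. It would be useful to find a simpler version, and to treat curved boundaries and other costs. We also do not know whether an exponent bounded in $d$ is possible when the densities are merely bounded or are allowed to vanish, since the regularity~\eqref{eq:reg} then fails.

\appendix
\section*{Supplementary Material}
\begin{itemize}
\item Appendix~\ref{app:prelim} proves Lemmas~\ref{lem:prelim} and~\ref{lem:adj}.
\item Appendix~\ref{app:solver} proves Proposition~\ref{prop:solver}.
\end{itemize}

\section{Stability and low-accuracy computations}\label{app:prelim}

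We use the Schauder estimate in divergence form~\cite[Ch.~8]{GT01}. Let $B$ be a uniformly elliptic matrix field bounded in $C^\alpha(\TT^d)$, and let $\int f=0$. Then the mean-zero solution of $\dive(B\nabla\omega)=f+\dive\phi$ satisfies
\begin{equation}\label{eq:schauder}
\Vert\omega\Vert_{C^{1,\alpha}}\le C(\Vert f\Vert_\infty+\Vert\phi\Vert_{C^\alpha}).
\end{equation}
We also use that the Fej\'er mean of degree $n$ of a function $f\in C^\alpha$ is within $Cn^{-\alpha}\Vert f\Vert_{C^\alpha}$ of $f$.

\begin{proof}[Proof of Lemma~\ref{lem:prelim}]
(i) We linearize as in~\cite{Loe05}. Suppose first that the four densities are smooth, and join the two pairs by segments $(\mu_t,\nu_t)$. The bounds~\eqref{eq:reg} hold uniformly in $t$. By the implicit function theorem, the mean-zero potential $u_t$ is differentiable in $t$. Differentiating $\nu_t(T_t)\det H_t=\mu_t$, and using that the cofactor matrix of $H_t$ is divergence free, we get
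\[
\dive(\mu_tH_t^{-1}\nabla\dot u_t)=\dot\mu_t-\dot\nu_t(T_t)\det H_t .
\]
Apply~\eqref{eq:schauder} and integrate in $t$. In general, mollify the densities. By~\eqref{eq:reg} and uniqueness, the potentials converge in $C^2$, and the bound passes to the limit.

(ii) On a grid of mesh $b$, let $\mu_b$ and $\nu_b$ have weights proportional to the values of $\mu$ and $\nu$. They are within $Cb^\alpha$ of $\mu$ and $\nu$ in $W_1$. Since the cost is Lipschitz, $W_2^2(\mu_b,\nu_b)\le W_2^2(\mu,\nu)+Cb^\alpha$. Sinkhorn's algorithm with rounding~\cite{AWR17} returns, in time $b^{-C}$, a coupling $\pi$ of $\mu_b$ and $\nu_b$ whose cost is within $b$ of the optimum.

We bound its error by the duality argument of~\cite{Gig11}. Let $\varphi=\frac12|\cdot|^2+u$ and write its conjugate as $\varphi^*=\frac12|\cdot|^2+u'$, where $u'$ is periodic and $C$-Lipschitz. As $\nabla^2\varphi\preceq C\,\Id$, for all $z,y\in\RR^d$,
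\[
c|y-T(z)|^2\le\varphi(z)+\varphi^*(y)-\langle z,y\rangle=\tfrac12|y-z|^2+u(z)+u'(y).
\]
The right side vanishes at $y=T(z)$, so $\int u\dd\mu+\int u'\dd\nu=-\frac12W_2^2(\mu,\nu)$. Integrate the inequality against $\pi$, with $y$ the lift nearest to $z$. This gives
\[
\int|y-z-v(z)|^2\dd\pi\le Cb^\alpha .
\]
Let $v_b$ be the conditional mean of $y-z$ given $z$, extended as a constant on each cell. By Jensen's inequality, $\Vert v_b-v\Vert_{L^2}\le Cb^{\alpha/2}$. The Fej\'er mean $\tilde v$ of $v_b$ of degree $n$ then satisfies
\[
\Vert\tilde v-v\Vert_{C^1}\le C(n^{-\alpha}+n^{d+1}b^{\alpha/2}).
\]
Take $n$ and $1/b$ to be suitable powers of $1/\eta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:adj}]
The rows of $\psi\,\Id$ are combinations, with bounded coefficients, of at most $CN^d$ fields $\phi$. Each $\phi$ is a coordinate vector times $\cos(2\pi\langle j,\cdot\rangle)$ or $\sin(2\pi\langle j,\cdot\rangle)$, with $|j|_\infty\le N$. By linearity, it suffices to find for each $\phi$ a scalar $\chi$ and a divergence-free $\sigma$ with
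\[
\Vert\phi-\sigma-\mu\,(\nabla\chi)\circ T\Vert_\infty\le C\theta,\qquad\theta=K^{-3}N^{-d}.
\]

Solve $\dive(\mu H^{-1}\nabla\omega)=\dive\phi$, and set $\chi^*=\omega\circ T^{-1}$ and $\sigma^*=\phi-\mu H^{-1}\nabla\omega$. Then $\sigma^*$ is weakly divergence free, and the residual of $(\chi^*,\sigma^*)$ is zero. By~\eqref{eq:reg} and~\eqref{eq:schauder},
\[
\Vert\chi^*\Vert_{C^{1,\alpha}}+\Vert\sigma^*\Vert_{C^\alpha}\le CN .
\]
Their Fej\'er means of degree $N'=\lceil(CN/\theta)^{1/\alpha}\rceil$ have residual at most $\theta$ and Fourier coefficients at most $CN$. These means also preserve the divergence constraint.

Any pair of degree $N'$ with coefficients at most $CN$ has $C^2$ norm at most $K^C$. Its residual therefore changes by at most $\theta$ if we replace $T$ by the approximation of Lemma~\ref{lem:prelim}(ii) at accuracy $K^{-C}$, and move the point to a grid of mesh $K^{-C}$. Now require every coordinate of this approximate residual to be at most $3\theta$ in absolute value on the grid. Together with the bounds on the coefficients and the divergence constraint, this is a linear program of size $K^C$. It remains feasible after its data are rounded to precision $K^{-C}$. It is solved in time $K^C$, and any solution has true residual at most $C\theta$.
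\end{proof}

\section{Analysis of the interpolated problem}\label{app:solver}

We prove Proposition~\ref{prop:solver}. To lighten notation, write $(\mu,\nu,v)$ for $(\mu^0,\nu^0,v^0)$, and apply Section~\ref{sec:rep} to this pair. Fix an integer $k>4/\delta$. Let $\Gg$ be the grid of mesh $b=\ell/\lceil K^2\rceil$ on the torus.

\paragraph{Smoothness of the solution.}
For any $x$, consider the rescaled potential
\[
\varphi_\ell(\zeta)=\ell^{-2}\big[\varphi(x+\ell\zeta)-\varphi(x)-\ell\langle T(x),\zeta\rangle\big].
\]
On the unit ball it is uniformly convex, bounded in $C^{2,\alpha}$, and solves
\[
\det\nabla^2\varphi_\ell=\frac{\mu(x+\ell\zeta)}{\nu(T(x)+\ell\nabla\varphi_\ell)} .
\]
By~\eqref{eq:interp}, the right side is a function of $(\zeta,\nabla\varphi_\ell)$ whose derivatives of each order are bounded independently of $\ell$. Differentiating the equation and iterating the interior Schauder estimates bounds $\varphi_\ell$ in every $C^j$ on the ball of radius $1/2$. Hence
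\begin{equation}\label{eq:smooth}
\Vert\partial^\gamma v\Vert_\infty\le C_\gamma\ell^{1-|\gamma|}\qquad(|\gamma|\ge1).
\end{equation}

\paragraph{The iteration.}
Suppose we have values $w$ on $\Gg$ within $e$ of $v$, where $\epsilon^3\le e\le e_*$. Lemma~\ref{lem:prelim}(ii) provides them for $e=e_*$. Set $h=\max\{K^3e,\ell/K\}$, so that $kh\le r$. For $x\in\Gg$, $a=w(x)$ and $h\le\tau\le r$, let
\begin{multline*}
I_\tau(w)=\Big(\frac b\tau\Big)^d\sum_{z\in b\ZZ^d}\Big[\nabla^2g\Big(\frac{z-x}{\tau}\Big)A^{-1}(w(z)-a)\\
-\frac{\tau\mu(z)}{\mu(x)}\nabla g\Big(A^{-1}\frac{z+w(z)-x-a}{\tau}\Big)+\frac{\tau\nu(z)}{\mu(x)}\nabla g\Big(A^{-1}\frac{z-x-a}{\tau}\Big)\Big].
\end{multline*}
This is a Riemann sum for $\int\Phi^a_{\tau,\zeta}(w,\mu,\nu)\dd\zeta$, after the change of variables $z=x+a+\tau A\zeta$ in the last term. Let $\mathcal Q_i$ be the composite $k$-point Gauss rule for $\int_{ih}^r(\cdot)\dd\tau/\tau$, on intervals of length at most $1/K$ in $\log\tau$. Its weights are positive and sum to at most $CL$. With $c_i=(-1)^{i-1}\binom ki$, which sum to $1$, the update is
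\[
w^+(x)=b^d\sum_{y\in\Gg}\Psi_y(w,\mu,\nu)-2\sum_{i=1}^kc_i\,\mathcal Q_i[I_\tau(w)] .
\]

\paragraph{Error of one step.}
We show that $|w^+(x)-v(x)|\le e/2$ by bounding four errors.

First, replace $w$ by $v$ in the sums, keeping $a$ fixed. By part (iii) of Propositions~\ref{prop:fine} and~\ref{prop:coarse}, this costs $O(L^CK^{-3}e)$. The terms with $|z-x|_\infty>L\tau$, which part (iii) does not cover, are negligible by Gaussian decay, because $e\le\tau$.

Second, replace the sums by integrals. By~\eqref{eq:interp} and~\eqref{eq:smooth}, the derivatives of order $j$ of the summands of $I_\tau(v)$ are $O((K/\ell)^j)$ times a Gaussian envelope at scale $\tau$. Those of $y\mapsto\Psi_y(v,\mu,\nu)$ are $O(K^C\ell^{-j})$, since the degrees in Lemma~\ref{lem:adj} are below $1/\ell$. By Poisson summation, the error is $O(K^{C-j})$ for every $j$, hence negligible. Up to negligible terms, the first sum is now $P_rv(x)$, and $2I_\tau(v)$ is $\tau\partial_\tau P_\tau v(x)$.

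Third, replace $\mathcal Q_i$ by the exact integral. Differentiating the kernel shows that $(\tau\partial_\tau)^jP_\tau v(x)=O(1)$ for each $j$, so this costs $O(LK^{-2k})=O(\epsilon^4)$. We are left with $\sum_ic_iP_{ih}v(x)$.

Fourth, $v(x)-\sum_ic_iP_{ih}v(x)$ is, up to sign, the $k$-th finite difference of $\tau\mapsto P_\tau v(x)$ at $0$ with step $h$. It is $O(h^{1+\alpha})$, and also $O((h/\ell)^k)$ by~\eqref{eq:smooth}. If $h=K^3e$, the first bound is $O(K^{-3}e)$ by~\eqref{eq:cut}. If $h=\ell/K$, the second is $O(\epsilon^4)$.

The total is $O(L^CK^{-3}e+\epsilon^4)$, which is at most $e/2$. This remains true if $w^+$ is computed with an additional error $O(L^C\epsilon^4)$.

\paragraph{Cost of one step.}
By Lemma~\ref{lem:adj}, the sums of $\Psi_y$ for all $x$ are combinations of $K^C$ fixed sums. They cost $O(b^{-d}K^C)$ in total.

There are $K^C$ values of $A$ and $O(LK)$ nodes $\tau$. Fix one of each. The values $I_\tau(w)$ for all the corresponding $x$ come from a bounded number of sums $\sum_z\lambda_z\Gamma((y_z-y'_x)/\tau)$. Here $\Gamma$ is a derivative of a Gaussian, the weights $\lambda_z=O((b/\tau)^d)$ do not depend on $x$, the sources $y_z$ are $z$ or $z+w(z)$, and the targets $y'_x$ are $x$ or $x+w(x)$.

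We evaluate these sums as in~\cite{GS91}. Discard the pairs at distance more than $L\tau$, whose contribution is negligible. Cut the torus into $O(b^{-d})$ boxes of side of order $\tau/K$, so that each box interacts with $O((LK)^d)$ others. For each interacting pair, expand $\Gamma$ to order $k$ about the two centers. This separates sources from targets, and each source box enters only through $O(1)$ moments. The total weight within range of a target is $O(L^d)$, so the error is $O(L^dK^{-k})=O(L^d\epsilon^4)$. One step thus costs $O(b^{-d}K^C)=O(\ell^{-d}K^C)$.

\paragraph{Conclusion.}
After at most $3L$ steps, the grid values are within $\epsilon^3$ of $v$. Define $\bar v$ by local tensor Lagrange interpolation of degree $k$. By~\eqref{eq:smooth}, its error is $O(\epsilon^3+(b/\ell)^k)$, which is at most $\epsilon^2$. By Poisson summation again, $b^d\sum_{y\in\Gg}|w(y)|^2\mu(y)$ is within $O(\epsilon^3)$ of $W_2^2(\mu,\nu)$. This completes the proof of Proposition~\ref{prop:solver}. \qed

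\end{document}
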